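\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\Ez}{\mathbb E_0}
\newcommand{\Et}{\mathbb E_0^{\N}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\title[The $\Et$ dichotomy]{The $\Et$ dichotomy for all non-archimedean Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Borel equivalence relation classifiable by countable structures is either essentially countable or admits a continuous embedding of $\Et$. This removes the hypothesis of a two-sided invariant metric from the Seventh Dichotomy Theorem of Hjorth and Kechris and from its extensions by Miller and Greb\'ik. In particular, a Borel action of any non-archimedean Polish group on a Polish space, with Borel orbit equivalence relation, is $\sigma$-lacunary if and only if $\Et$ does not continuously embed into that relation.
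\end{abstract}

\maketitle

\section{Introduction}

Let $\Ez$ be eventual equality on $2^\N$, and let $\Et$ be its countable power. An equivalence relation is \emph{essentially countable} if it is Borel reducible to a Borel equivalence relation with countable classes on a standard Borel space. It is \emph{classifiable by countable structures} if, for some countable language $L$, it is Borel reducible to isomorphism on the space $\Mod(L)$ of $L$-structures with universe $\N$. An \emph{embedding} is an injective reduction. It is well known that $\Et$ is not essentially countable; see \cite{HK01}.

A Polish group $\Gamma$ is \emph{non-archimedean} if its open subgroups form a neighborhood basis of the identity. It is \emph{tsi} if it has a compatible two-sided invariant metric. Given a Borel action $\Gamma\curvearrowright X$, we write $E^X_\Gamma$ for the orbit equivalence relation. For $\Delta\subseteq\Gamma$, a set $B\subseteq X$ is \emph{$\Delta$-lacunary} if $x,y\in B$ and $y\in\Delta\cdot x$ imply $x=y$. The action is \emph{$\sigma$-lacunary} if $X$ is a union of invariant Borel sets $X_n$, $n\in\N$, each of which contains a Borel set that meets every orbit in $X_n$ and is $\Delta_n$-lacunary for some open neighborhood $\Delta_n$ of the identity.

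\subsection*{Previous results}
In this list, $E^X_\Gamma$ is assumed to be Borel.
\begin{itemize}
\item Hjorth and Kechris \cite[Theorem 8.1]{HK01} proved their Seventh Dichotomy Theorem: if $\Gamma$ is non-archimedean and tsi, and $E$ is Borel reducible to $E^X_\Gamma$, then either $E$ is essentially countable or $\Et$ embeds into $E$.
\item Miller \cite{Mi} gave a classical proof for $E^X_\Gamma$, with essential countability strengthened to $\sigma$-lacunarity. For general tsi groups he characterized the failure of $\sigma$-lacunarity by the existence of certain homomorphisms.
\item Greb\'ik \cite{Gr1} showed that essential countability implies $\sigma$-lacunarity for actions of all Polish groups. In \cite{Gr2} he extended the dichotomy to all tsi groups $\Gamma$, provided that $E^X_\Gamma$ is classifiable by countable structures.
\end{itemize}
To our knowledge these are the strongest previous forms of the dichotomy, and all of them require a tsi group. The question of removing this hypothesis goes back to Hjorth and Kechris \cite{HK97,HK01}.

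\subsection*{New results}
We remove the hypothesis altogether.

\begin{mainthm}\label{thm:main}
Let $E$ be a Borel equivalence relation on a Polish space $X$, or more generally on an analytic metrizable space $X$. If $E$ is classifiable by countable structures, then exactly one of the following holds.
\begin{enumerate}
\item $E$ is essentially countable.
\item There is a continuous embedding of $\Et$ into $E$.
\end{enumerate}
\end{mainthm}

Thus $\Et$ is the least Borel equivalence relation that is classifiable by countable structures and not essentially countable.

\begin{maincor}\label{cor:lac}
Let $\Gamma\curvearrowright X$ be a Borel action of a Polish group on a Polish space, with $E^X_\Gamma$ Borel. Suppose that $\Gamma$ is non-archimedean, or merely that $E^X_\Gamma$ is classifiable by countable structures. Then exactly one of the following holds.
\begin{enumerate}
\item The action is $\sigma$-lacunary.
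\item There is a continuous embedding of $\Et$ into $E^X_\Gamma$.
\end{enumerate}
\end{maincor}

Together with Hjorth's turbulence dichotomy \cite{Hj}, this identifies the obstructions to $\sigma$-lacunarity for every Polish group.

\begin{maincor}\label{cor:all}
Let $\Gamma\curvearrowright X$ be a continuous action of a Polish group on a Polish space, with $E^X_\Gamma$ Borel. The action fails to be $\sigma$-lacunary if and only if $\Et$ embeds continuously into $E^X_\Gamma$ or some turbulent Polish $\Gamma$-space admits a continuous equivariant injection into $X$.
\end{maincor}

The assumption that $E$ is Borel cannot be dropped from Theorem~\ref{thm:main}. Isomorphism of countable abelian $p$-groups is not Borel, hence not essentially countable, and yet not even $\Ez$ reduces to it; see \cite{FS,HK95}.

\subsection*{Method}
We first replace $E$ by isomorphism on a class of rigid structures. If $E$ is not essentially countable, a Gandy--Harrington generic argument yields one structure $M$ in the class that is not pointwise definable over any finite set. We then construct a continuous family of structures by repeatedly doubling finite flags $B_0\subseteq\dots\subseteq B_m$ of subsets of $M$. The difficulty is that two copies of $B_j$ may together define the points of $B_{j+1}$ that must be moved later. We handle this with an ordinal rank. If points of rank $\infty$ exist over every finite set, the damage can be repaired one level at a time. Otherwise, after naming a finite set that minimizes the rank, the damage can be avoided. This is Lemma~\ref{lem:double}, the main new step.

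The rank is a variant of Deissler's rank \cite{De}. The division into two cases is suggested by Gao's characterization of automorphism groups with a complete left-invariant metric \cite{Gao98}; see \cite{Al} for related closure operators. Lemma~\ref{lem:ext} is an analogue of Neumann's separation lemma for permutation groups. Section~\ref{sec:rigid} is standard Scott analysis, and Lemma~\ref{lem:K0} is close to the characterization of essential countability in \cite{HK96}. The graphs $G_k$ of Section~\ref{sec:hom} and the plan of Section~\ref{sec:emb} are taken from Miller \cite{Mi}.

Sections~\ref{sec:rigid}--\ref{sec:emb} prove Theorem~\ref{thm:main}. Its alternatives are exclusive because $\Et$ is not essentially countable. So \emph{we fix $E$ and $X$ as in the theorem and assume that $E$ is not essentially countable}. For a finite sequence or finite partial function $t$, we write $[t]$ for the basic open set of its extensions.

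\section{Reduction to rigid structures}\label{sec:rigid}

A structure is \emph{rigid} if its only automorphism is the identity.

\begin{lemma}\label{lem:rigid}
There are a countable relational language $L$, a continuous surjection $p\colon\N^\N\to X$, and a continuous map $h\colon\N^\N\to\Mod(L)$ such that every $h(w)$ is rigid and
\[
p(w)\mathrel Ep(w')\iff h(w)\cong h(w').
\]
\end{lemma}

\begin{proof}
Let $f_0\colon X\to\Mod(L_0)$ be a Borel reduction of $E$ to isomorphism, where we may take $L_0$ relational. For $\alpha<\omega_1$, write $(M,\bar a)\equiv_\alpha(N,\bar b)$ if the tuples have the same length and atomic type and, for every $\beta<\alpha$,
\[
\forall c\,\exists d\ (M,\bar ac)\equiv_\beta(N,\bar bd)
\quad\text{and}\quad
\forall d\,\exists c\ (M,\bar ac)\equiv_\beta(N,\bar bd).
\]
These are Borel equivalence relations, decreasing in $\alpha$.

The set $A=\{(f_0(x),f_0(y)):(x,y)\notin E\}$ is analytic and contains no isomorphic pair. We claim that for some $\alpha<\omega_1$ it contains no $\equiv_\alpha$-equivalent pair. Consider the linear orders $\prec$ on $\N$ for which there are $(M,N)\in A$ and nonempty sets $J_i$ of finite partial isomorphisms from $M$ to $N$ with the following property: whenever $j\prec i$, each member of $J_i$ extends to a member of $J_j$ with any prescribed point in its domain, and likewise for its range. These orders form an analytic set. If the claim fails, this set contains every well-order of $\N$. The set of well-orders is not analytic, so it then contains an ill-founded order too. A back-and-forth construction along a descending sequence gives an isomorphic pair in $A$, a contradiction. Fix $\alpha$ as in the claim.

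For $M\in\Mod(L_0)$ define a countably infinite structure $M^*$ as follows. Its elements are the $\equiv_\alpha$-classes $\langle\bar a\rangle$ of finite tuples from $M$. Unary relations record the length of $\bar a$ and the atomic formulas that $\bar a$ satisfies. One binary relation consists of all pairs $(\langle\bar a\rangle,\langle\bar ac\rangle)$. Clearly $M\cong N$ implies $M^*\cong N^*$.

Let $\pi\colon M^*\to N^*$ be an isomorphism. We show by induction on $\beta\le\alpha$ that
\[
\pi\langle\bar a\rangle=\langle\bar b\rangle\ \Longrightarrow\ (M,\bar a)\equiv_\beta(N,\bar b).
\]
The unary relations ensure that lengths and atomic types agree. Let $\gamma<\beta$ and $c\in M$. Then $\pi\langle\bar ac\rangle=\langle\bar b'd'\rangle$ for some $\bar b',d'$ with $(N,\bar b')\equiv_\alpha(N,\bar b)$. Choose $d$ with $(N,\bar b'd')\equiv_\gamma(N,\bar bd)$. The induction hypothesis gives $(M,\bar ac)\equiv_\gamma(N,\bar bd)$. The other direction is symmetric.

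It follows that $M^*$ is rigid and that $M^*\cong N^*$ implies $M\equiv_\alpha N$. Enumerating the classes by their first representatives in a fixed enumeration of $\N^{<\N}$, we may regard $M\mapsto M^*$ as a Borel map into some $\Mod(L)$. Then $f(x)=f_0(x)^*$ is a Borel reduction of $E$ to isomorphism, with rigid values.

Finally, take a continuous surjection $p_0\colon\N^\N\to X$. The map $f\circ p_0$ is continuous for some finer Polish topology, so there is a continuous surjection $p_1\colon\N^\N\to\N^\N$ with $f\circ p_0\circ p_1$ continuous \cite[7.9, 13.11]{Ke}. Put $p=p_0\circ p_1$ and $h=f\circ p$.
\end{proof}

\section{A generic structure}\label{sec:generic}

Fix $L,p,h$ as in Lemma~\ref{lem:rigid} and write $\Mod=\Mod(L)$. All lightface classes below are relative to one fixed real in which $L$ and $h$ are recursive. In particular there are only countably many $\Sigma^1_1$ sets, and
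\[
K=\{M\in\Mod:\exists w\ h(w)\cong M\}
\]
is one of them. We use three standard facts of effective descriptive set theory; see \cite{HKL} or \cite[Chapter 1]{Gao}.
\begin{itemize}
\item[(E1)] The \emph{Gandy--Harrington topology} on $\Mod$, generated by the $\Sigma^1_1$ sets, is a Baire space topology. So is the topology on $\Mod^2$ generated by its $\Sigma^1_1$ subsets.
\item[(E2)] Disjoint $\Sigma^1_1$ sets can be separated by a $\Delta^1_1$ set, uniformly in their indices.
\item[(E3)] The $\Delta^1_1$ sets can be enumerated by a $\Pi^1_1$ set of integer codes so that, on codes, membership and non-membership are both uniformly $\Pi^1_1$.
\end{itemize}
In this section, topological notions on $\Mod$ and $\Mod^2$ refer to the topologies in (E1). The word ``Borel'' keeps its usual meaning.

\subsection*{Predicates and definable closure}
An $n$-ary \emph{predicate} is an isomorphism-invariant set $P\subseteq\Mod\times\N^n$. Put $P^M=\{\bar a:(M,\bar a)\in P\}$ and $P_{\bar a}=\{M:(M,\bar a)\in P\}$. If $U\subseteq\Mod$ is $\Sigma^1_1$, then
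\[
[U,\bar a]=\{(N,\bar b):\exists M\in U\ (M,\bar a)\cong(N,\bar b)\}
\]
is a $\Sigma^1_1$ predicate.

Let $M\in\Mod$; we also write $M$ for its universe. A relation on $M$ is \emph{basic} if it is $P^M$ for a $\Sigma^1_1$ predicate $P$. It is \emph{locally basic} if it is a union of basic relations. For $A\subseteq M$, a relation is \emph{$A$-basic} if it has the form $\{\bar x:(\bar a,\bar x)\in R\}$ with $R$ basic and $\bar a$ a tuple from $A$. The $A$-basic relations include equality, inequality and the singletons from $A$. They are closed under finite unions, finite intersections, products, projections and permutations of coordinates.

An $(n+1)$-ary predicate $F$, where $n\geq0$, is \emph{functional} if $F^M$ is the graph of a partial $n$-ary function for every $M\in\Mod$. For any $A\subseteq M$ let
\[
\dcl^M(A)=\{F^M(\bar a):F\text{ a functional $\Sigma^1_1$ predicate},\ \bar a\in A^{<\N}\cap\operatorname{dom}F^M\}.
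\]
Functional $\Sigma^1_1$ predicates include the coordinate projections and are closed under composition. Hence $A\subseteq\dcl^M(A)=\dcl^M(\dcl^M(A))$. When $A$ is finite, it suffices to use one fixed tuple $\bar a$ enumerating $A$. Put
\[
K_0=\{M\in\Mod:\dcl^M(A)=M\text{ for some finite }A\}.
\]

\begin{lemma}\label{lem:K0}
The set $K\setminus K_0$ is nonempty and $\Sigma^1_1$.
\end{lemma}

\begin{proof}
If a $\Sigma^1_1$ predicate is contained in a $\Pi^1_1$ predicate, then some $\Delta^1_1$ predicate lies between them. Indeed, alternately apply (E2) and close under isomorphism. The union of the resulting increasing, uniformly $\Delta^1_1$ sequence of separating sets is invariant and $\Delta^1_1$.

Let $F$ be a functional $\Sigma^1_1$ predicate. Choose a $\Delta^1_1$ predicate $D$ with
\[
F\subseteq D\subseteq\{(M,\bar a,b):\forall b'\,((M,\bar a,b')\in F\Rightarrow b'=b)\}.
\]
Then $\{(M,\bar a,b)\in D:\forall b'\,((M,\bar a,b')\in D\Rightarrow b'=b)\}$ is a functional $\Delta^1_1$ predicate containing $F$. Consequently, $M\in K_0$ if and only if there is $\bar a$ such that for every $b$ some functional $\Delta^1_1$ predicate contains $(M,\bar a,b)$. Being a code for such a predicate is a $\Pi^1_1$ condition by (E3), so $K_0$ is $\Pi^1_1$. It is also Borel, since there are only countably many such predicates.

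It remains to show that isomorphism on $K_0$ is essentially countable, since then $K\subseteq K_0$ would make $E$ essentially countable via the map $f$ from the proof of Lemma~\ref{lem:rigid}. Say that $\bar a$ \emph{generates} $M$ if $\dcl^M(\bar a)=M$. In that case list the values $F^M(\bar a)$ according to a fixed enumeration of the functional $\Delta^1_1$ predicates, omitting undefined values and repetitions. This gives a bijection $\N\to M$. Let $M[\bar a]$ be the pullback of $M$ along it. The structure $M[\bar a]$ is isomorphic to $M$, is a Borel function of $(M,\bar a)$, and depends only on the isomorphism type of $(M,\bar a)$.

Thus every $M[\bar a]$ lies in the Borel set
\[
T=\{N\in K_0:N=N[\bar b]\text{ for some $\bar b$ generating }N\}.
\]
Two structures $N,N'\in T$ are isomorphic exactly when $N'=N[\bar b]$ for some $\bar b$ generating $N$. So isomorphism on $T$ is Borel and has countable classes. The map sending $M\in K_0$ to $M[\bar a]$, for the first $\bar a$ generating $M$, is a Borel reduction to it.
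\end{proof}

\begin{lemma}\label{lem:open}
Let $R$ be a predicate such that every $R_{\bar a}$ has the Baire property. Then $R^M$ is locally basic for comeagerly many $M$.
\end{lemma}

\begin{proof}
Choose open sets $O_{\bar a}$ with $R_{\bar a}\mathbin\triangle O_{\bar a}$ meager. Let $C$ be the comeager set of structures that lie in none of these symmetric differences and on the boundary of no $O_{\bar a}$.

Let $M\in C$ and $\bar a\in R^M$. Choose a $\Sigma^1_1$ set $U$ with $M\in U\subseteq O_{\bar a}$. The basic relation $[U,\bar a]^M$ contains $\bar a$, and we claim that it is contained in $R^M$. Suppose that it contains some $\bar b\notin R^M$. Then $M$ is outside the closure of $O_{\bar b}$, so there is a $\Sigma^1_1$ set $V\ni M$ disjoint from $O_{\bar b}$. The set
\[
W=\{(N,N')\in U\times V:(N,\bar a)\cong(N',\bar b)\}
\]
is nonempty and $\Sigma^1_1$. Both projections $\Mod^2\to\Mod$ are continuous and open, so $C\times C$ is comeager in $\Mod^2$. By (E1) there is $(N,N')\in W\cap(C\times C)$. Then $\bar a\in R^N$ and $\bar b\notin R^{N'}$, contradicting the invariance of $R$.
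\end{proof}

\subsection*{A larger closure}
For $M\in\Mod$ and finite $A\subseteq M$ define
\begin{align*}
\cl^M_0(A)&=\dcl^M(A),\\
\cl^M_{\alpha+1}(A)&=\bigcup\{S\subseteq M:S\text{ is $A$-basic and }S\subseteq\cl^M_\alpha(C)\text{ for some finite }C\supseteq A\},
\end{align*}
and take unions at limit ordinals. By induction these sets increase with $A$. If $b\in\dcl^M(A)$ then $\{b\}$ is $A$-basic, so $\cl^M_0(A)\subseteq\cl^M_1(A)$. Since the successor operation is monotone, the sets also increase with $\alpha$. They therefore stabilize at some countable ordinal, simultaneously for all $A$. Let $\cl^M(A)$ be the final value. Then
\begin{equation}\label{eq:fix}
\cl^M(A)=\bigcup\{S\subseteq M:S\text{ is $A$-basic and }S\subseteq\cl^M(C)\text{ for some finite }C\supseteq A\}.
\end{equation}
All these definitions are isomorphism-invariant. The closure of a tuple means the closure of its set of entries.

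\begin{proposition}\label{prop:M}
There is $M\in K$ with the following properties, where $A$ ranges over finite subsets of $M$.
\begin{itemize}
\item[(M1)] $\dcl^M(A)\ne M$.
\item[(M2)] If $\{b\}$ is $A$-basic, then $b\in\dcl^M(A)$.
\item[(M3)] If $S\subseteq M$ is $A$-basic, then $M\setminus\dcl^M(S)$ is a union of $A$-basic sets.
\item[(M4)] For each $n$, the relation $\{(\bar x,y)\in M^{n+1}:y\in\cl^M(\bar x)\}$ and its complement are locally basic.
\end{itemize}
\end{proposition}

\begin{proof}
Property (M1) holds on the nonempty open set $K\setminus K_0$. By (E1), it suffices to show that each of the other properties holds on a comeager set.

For (M2), let $P$ be a $\Sigma^1_1$ predicate of positive arity. Let $Q$ be the $\Sigma^1_1$ predicate of those $(M,\bar a)$ for which at least two points $b$ satisfy $(\bar a,b)\in P^M$. Comeagerly many $M$ avoid the boundaries of all the open sets $Q_{\bar a}$, for all $P$. Suppose that $M$ is such a structure and that $b$ is the only point with $(\bar a,b)\in P^M$. There is a $\Sigma^1_1$ set $U\ni M$ disjoint from $Q_{\bar a}$. By invariance, $[U,\bar a]$ is disjoint from $Q$. So $\{(N,\bar x,y)\in P:(N,\bar x)\in[U,\bar a]\}$ is a functional $\Sigma^1_1$ predicate witnessing $b\in\dcl^M(\bar a)$.

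For (M3), apply Lemma~\ref{lem:open} to each of the countably many predicates
\[
R=\bigl\{(M,\bar x,y):y\notin\dcl^M(\{z:(\bar x,z)\in P^M\})\bigr\},
\]
where $P$ is a $\Sigma^1_1$ predicate. Their sections $R_{\bar x,y}$ are closed.

For (M4), let $H_\alpha(A,b)=\{M:b\in\cl^M_\alpha(A)\}$. By induction on $\alpha<\omega_1$, this set belongs to the $\sigma$-algebra generated by the $\Sigma^1_1$ sets, so it has the Baire property. In a second countable space, any disjoint family of nonmeager sets with the Baire property is countable. Hence there is $\alpha<\omega_1$ such that $H_{\alpha+1}(A,b)\setminus H_\alpha(A,b)$ is meager for all $A$ and $b$. Then $\cl^M=\cl^M_\alpha$ for comeagerly many $M$. So each set $\{M:b\in\cl^M(A)\}$ has the Baire property, and Lemma~\ref{lem:open} applies to the predicates in (M4).
\end{proof}

\section{The doubling lemma}\label{sec:double}

Fix $M$ as in Proposition~\ref{prop:M}, and drop the superscript from $\dcl$ and $\cl$. In this section $A,B,C,D$ denote finite subsets of $M$, and $Ab$ abbreviates $A\cup\{b\}$.

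\begin{lemma}\label{lem:cl}
\leavevmode
\begin{enumerate}
\item[(a)] $\dcl(\cl_\alpha(A))=\cl_\alpha(A)$ for every $\alpha$.
\item[(b)] If $b\in\cl(A)$, then $\cl(Ab)=\cl(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on $\alpha$; the zero and limit cases are clear. Suppose that $d=F^M(b_1,\dots,b_r)$, where $F$ is a functional $\Sigma^1_1$ predicate and each $b_i\in\cl_{\alpha+1}(A)$. Choose $A$-basic sets $S_i\ni b_i$ and a single $C\supseteq A$ with all $S_i\subseteq\cl_\alpha(C)$. The image of $S_1\times\dots\times S_r$ under $F^M$ is $A$-basic and contains $d$. It is contained in $\cl_\alpha(C)$ by the induction hypothesis. So $d\in\cl_{\alpha+1}(A)$.

(b) We show by induction on $\alpha$, for all $A$ simultaneously, that $b\in\cl_\alpha(A)$ implies $\cl(Ab)\subseteq\cl(A)$. If $b\in\dcl(A)$, then every $Ab$-basic set is $A$-basic, and \eqref{eq:fix} applies. The limit case is clear.

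Suppose that $b\in S\subseteq\cl_\alpha(C)$, where $S$ is $A$-basic and $C\supseteq A$, and let $d\in\cl(Ab)$. By (M4) there is an $A$-basic relation $Q\ni(b,d)$ such that $d'\in\cl(Ab')$ for all $(b',d')\in Q$. The set
\[
T=\{d':\exists b'\in S\ (b',d')\in Q\}
\]
is $A$-basic and contains $d$. For each $b'\in S$, the induction hypothesis gives $\cl(Ab')\subseteq\cl(Cb')\subseteq\cl(C)$. Thus $T\subseteq\cl(C)$, and $d\in\cl(A)$ by \eqref{eq:fix}.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $A\subseteq C$, let $Q\subseteq M^r$ be $A$-basic, and let $I$ be a set of coordinates. If some $\bar b\in Q$ satisfies $b_i\notin\cl(A)$ for all $i\in I$, then some $\bar b'\in Q$ satisfies $b'_i\notin\cl(C)$ for all $i\in I$.
\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being trivial. Choose $q\in I$ so that $\cl(Ab_q)$ is minimal under inclusion among the sets $\cl(Ab_i)$, $i\in I$. Let $J=\{i\in I:b_i\in\cl(Ab_q)\}$, and note that $q\in J$. For $i\in J$, Lemma~\ref{lem:cl}(b) gives $\cl(Ab_i)\subseteq\cl(Ab_q)$. Minimality then gives $b_q\in\cl(Ab_i)$. By (M4) we may shrink $Q$, keeping it $A$-basic and keeping $\bar b\in Q$, so that every $\bar x\in Q$ satisfies
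\[
x_q\in\cl(Ax_i)\quad(i\in J),\qquad x_i\notin\cl(Ax_q)\quad(i\in I\setminus J).
\]

The projection of $Q$ to coordinate $q$ is $A$-basic and contains $b_q\notin\cl(A)$. By \eqref{eq:fix}, it contains some $e\notin\cl(C)$. Apply the induction hypothesis to $Ae\subseteq Ce$, the nonempty $Ae$-basic set $\{\bar x\in Q:x_q=e\}$, and $I\setminus J$. We obtain $\bar b'\in Q$ with $b'_q=e$ and $b'_i\notin\cl(Ce)$ for all $i\in I\setminus J$. Finally, if $b'_i\in\cl(C)$ for some $i\in J$, then
\[
e\in\cl(Ab'_i)\subseteq\cl(Cb'_i)=\cl(C),
\]
a contradiction.
\end{proof}

We now define a finite set $A_*$ and, for $B\supseteq A_*$, what it means for $D$ to be \emph{free over} $B$. There are two cases.

\smallskip
\noindent\textbf{Case I:} $\cl(A)\ne M$ for every finite $A$. Put $A_*=\emptyset$. Call $D$ free over $B$ if $D\cap\cl(B)=\emptyset$.

\smallskip
\noindent\textbf{Case II:} $\cl(A)=M$ for some finite $A$. Let $\rho$ be the least ordinal such that $\cl_\rho(A)=M$ for some finite $A$, and let $A_*$ be such a set. Call $D$ free over $B$ if there is an $A_*$-basic set $S\supseteq B$ with $D\cap\dcl(S)=\emptyset$.

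\smallskip
In both cases, a set that is free over $B$ is disjoint from $\dcl(B)$.

\begin{lemma}\label{lem:exist}
For every finite $B\supseteq A_*$ there is $e\in M$ such that $\{e\}$ is free over $B$.
\end{lemma}

\begin{proof}
This is immediate in Case I. In Case II we have $\rho>0$ by (M1), so $B\subseteq\cl_{\beta+1}(A_*)$ for some $\beta<\rho$. Taking a finite union of witnesses, we find an $A_*$-basic set $S\supseteq B$ and a finite $C$ with $S\subseteq\cl_\beta(C)$. By Lemma~\ref{lem:cl}(a) and the minimality of $\rho$, we have $\dcl(S)\subseteq\cl_\beta(C)\ne M$. Take any $e\notin\dcl(S)$.
\end{proof}

A \emph{flag of height $m$} consists of finite sets
\[
A_*=B_0\subseteq B_1\subseteq\dots\subseteq B_m\subseteq M
\]
together with sets $D_j\subseteq B_{j+1}$, for $j<m$, such that $D_j$ is free over $B_j$. By fixing an enumeration of $B_m$, we regard maps $B_m\to M$ as tuples, so that we may speak of basic sets of such maps.

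\begin{lemma}[Doubling]\label{lem:double}
Let $(B_j)_{j\le m},(D_j)_{j<m}$ be a flag, let $k<m$, and let $e\in D_k$. Let $P$ be a basic set of maps $B_m\to M$ that contains the inclusion map $\id$. Then there are injections $u_0,u_1\in P$ such that:
\begin{enumerate}
\item[(a)] $u_0$ and $u_1$ are the identity on $B_k$;
\item[(b)] $u_0(e)\ne u_1(e)$;
\item[(c)] the sets $B'_j=u_0(B_j)\cup u_1(B_j)$ and $D'_j=u_0(D_j)\cup u_1(D_j)$ form a flag of height $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose an $A_*$-basic set $Q$ of injections with $\id\in Q\subseteq P$. In Case I, (M4) allows us to require that
\begin{equation}\label{eq:QI}
u(D_j)\cap\cl(u(B_j))=\emptyset\qquad(u\in Q,\ j<m).
\end{equation}
In Case II, choose $A_*$-basic sets $S_j\supseteq B_j$ with $D_j\cap\dcl(S_j)=\emptyset$. Then (M3) allows us to require that
\begin{equation}\label{eq:QII}
u(B_j)\subseteq S_j\quad\text{and}\quad u(D_j)\cap\dcl(S_j)=\emptyset\qquad(u\in Q,\ j<m).
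\end{equation}

The set $\{u(e):u\in Q,\ u\res B_k=\id\}$ is $B_k$-basic and contains $e$. Since $e\notin\dcl(B_k)$, it is not a singleton, by (M2). So there are $u_0,u_1\in Q$ satisfying (a) and (b). In particular $B'_0=A_*$. In Case II we are done, because by \eqref{eq:QII} the set $S_j$ witnesses that $D'_j$ is free over $B'_j$.

In Case I, \eqref{eq:QI} shows that $D'_j$ is free over $B'_j=B_j$ for every $j\le k$. We treat $j=k+1,\dots,m-1$ in increasing order, modifying $u_0$ and $u_1$ within $Q$. At step $j$, put $C=u_0(B_j)\cup u_1(B_j)$. For each $i<2$, the set
\[
\{u\in Q:u\res B_j=u_i\res B_j\}
\]
is $u_i(B_j)$-basic and contains $u_i$. By \eqref{eq:QI} and Lemma~\ref{lem:ext}, it contains a map $u$ with $u(D_j)\cap\cl(C)=\emptyset$. Replace $u_i$ by this map. Now $D'_j$ is free over $B'_j=C$.

Step $j$ changes neither map on $B_j$. This set contains $B_k$, the point $e$, and $B_l\cup D_l$ for every $l<j$. So the step preserves (a), (b), and freeness at all lower levels. After the last step, (c) holds.
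\end{proof}

\section{A homomorphism}\label{sec:hom}

Fix $k_n\le n$ and $s_n\in2^n$, for $n\in\N$, such that
\begin{equation}\label{eq:dense}
\text{for all $k\in\N$ and $t\in2^{<\N}$ there is $n$ with $k_n=k$ and $t\sqsubseteq s_n$.}
\end{equation}
The sets $I_k=\{n:k_n=k\}$ are infinite and partition $\N$. Via a homeomorphism, we identify $\Et$ with the relation on $2^\N$ given by
\[
c\sim d\iff\{n\in I_k:c(n)\ne d(n)\}\text{ is finite for every }k.
\]
As in \cite{Mi}, let $G_k$ be the graph on $2^\N$ whose edges join $s_n\cat0\cat z$ to $s_n\cat1\cat z$, for $n\in I_k$ and $z\in2^\N$. A set is \emph{$G_k$-independent} if no edge of $G_k$ joins two of its points.

\begin{proposition}\label{prop:hom}
There is a continuous map $\varphi\colon2^\N\to X$ such that:
\begin{enumerate}
\item[(a)] $c\sim d$ implies $\varphi(c)\mathrel E\varphi(d)$;
\item[(b)] for every $k$, the preimage of each $E$-class is a countable union of analytic $G_k$-independent sets.
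\end{enumerate}
\end{proposition}

\begin{proof}
For $t\in\N^{<\N}$ and a tuple $a\in M^l$, say that $a$ \emph{fits} $t$ if there are $w\in[t]$ and an isomorphism $h(w)\to M$ sending $i$ to $a(i)$ for all $i<l$. Such a tuple is injective. For fixed $t$ and $l$, the tuples that fit $t$ form the basic relation $[h([t]),(0,\dots,l-1)]^M$.

\smallskip
\noindent\emph{The construction.}
At stage $n$ we will have a flag $(B^n_j)_{j\le n+1},(D^n_j)_{j\le n}$, whose top set we denote by $B^n=B^n_{n+1}$. For each $s\in2^n$ we will also have:
\begin{itemize}
\item a sequence $t_s\in\N^n$;
\item a tuple $a_s$ from $B^n$, of length at least $n$, that fits $t_s$;
\item points $e^s_k\in D^n_k$ for all $k\le n$.
\end{itemize}
Consecutive stages will be linked by injections $u_{n,0},u_{n,1}\colon B^n\to B^{n+1}$ satisfying the following, for all $s\in2^n$ and $i<2$.
\begin{enumerate}
\item[(C1)] $u_{n,i}(B^n_j)\subseteq B^{n+1}_j$ for $j\le n+1$, and $u_{n,i}$ is the identity on $B^n_{k_n}$.
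\item[(C2)] $t_s\sqsubseteq t_{s\cat i}$ and $u_{n,i}\circ a_s\sqsubseteq a_{s\cat i}$, and the range of $a_{s\cat i}$ contains $u_{n,i}(B^n)$.
\item[(C3)] $e_k^{s\cat i}=u_{n,i}(e^s_k)$ for $k\le n$.
\item[(C4)] $e_{k_n}^{s_n\cat0}\ne e_{k_n}^{s_n\cat1}$.
\end{enumerate}

To begin, use Lemma~\ref{lem:exist} to choose $e^\emptyset_0$ so that $D^0_0=\{e^\emptyset_0\}$ is free over $B^0_0=A_*$, and put $B^0_1=A_*\cup D^0_0$. Let $a_\emptyset$ and $t_\emptyset$ be empty. Then $a_\emptyset$ fits $t_\emptyset$ because $M\in K$.

Given stage $n$, let $P$ be the set of maps $u\colon B^n\to M$ such that $u\circ a_s$ fits $t_s$ for every $s\in2^n$. This set is basic and contains $\id$. Apply Lemma~\ref{lem:double} to $P$, with $k=k_n$ and $e=e^{s_n}_{k_n}$. It gives injections $u_{n,0},u_{n,1}$ and a flag $(B^{n+1}_j)_{j\le n+1},(D^{n+1}_j)_{j\le n}$. Define the points $e_k^{s\cat i}$ for $k\le n$ by (C3). Then (C1) and (C4) hold.

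For each $s$ and $i$, choose $w\in[t_s]$ and an isomorphism $\pi\colon h(w)\to M$ extending $u_{n,i}\circ a_s$. Put $t_{s\cat i}=w\res(n+1)$ and $a_{s\cat i}=\pi\res l$, where $l>n$ is large enough for (C2). Finally, use Lemma~\ref{lem:exist} to choose $e'$ with $\{e'\}$ free over $B^{n+1}_{n+1}$. Put $D^{n+1}_{n+1}=\{e'\}$ and $e^{s\cat i}_{n+1}=e'$ for all $s$ and $i$. Let $B^{n+1}_{n+2}$ consist of $B^{n+1}_{n+1}$, the point $e'$, and the entries of all the tuples $a_{s\cat i}$. This completes stage $n+1$.

For $c\in2^\N$ put
\[
w_c=\bigcup_nt_{c\res n},\qquad M_c=h(w_c),\qquad\varphi(c)=p(w_c).
\]
These are continuous functions of $c$, and $\varphi(c)\mathrel E\varphi(d)$ if and only if $M_c\cong M_d$. For each $n$, choose $w_n\in[t_{c\res n}]$ witnessing that $a_{c\res n}$ fits $t_{c\res n}$. Then $h(w_n)\to M_c$ in the usual topology of $\Mod$. Hence, for every relation symbol $R$ and all $i_1,\dots,i_r\in\N$, the equivalence
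\begin{equation}\label{eq:limit}
M_c\models R(i_1,\dots,i_r)\iff M\models R(a_{c\res n}(i_1),\dots,a_{c\res n}(i_r))
\end{equation}
holds for all sufficiently large $n$.

\smallskip
\noindent\emph{Proof of (a).}
Let $c\sim d$. We claim that for each $i\in\N$ there is $i'\in\N$ such that
\begin{equation}\label{eq:iso}
a_{c\res n}(i)=a_{d\res n}(i')\quad\text{for all sufficiently large }n.
\end{equation}
For $n>i$ put $x_n=a_{c\res n}(i)$, and let $j=i+2$. Then $x_{i+1}\in B^{i+1}_j$. By (C1) and (C2), we have $x_{n+1}=u_{n,c(n)}(x_n)$ and $x_n\in B^n_j$ for all $n>i$.

Since $c\sim d$, there is $m>i$ such that every $n\ge m$ with $c(n)\ne d(n)$ satisfies $k_n\ge j$. For such $n$, both $u_{n,0}$ and $u_{n,1}$ fix $x_n$. Therefore $x_{n+1}=u_{n,d(n)}(x_n)$ for all $n\ge m$. By (C2), there is $i'$ with $x_{m+1}=a_{d\res(m+1)}(i')$, and then $x_n=a_{d\res n}(i')$ for all $n>m$. This proves the claim.

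The tuples $a_s$ are injective, and the claim also holds with $c$ and $d$ interchanged. So \eqref{eq:iso} defines a bijection $\pi_{c,d}\colon i\mapsto i'$ of $\N$. By \eqref{eq:limit}, it is an isomorphism $M_c\to M_d$.

\smallskip
\noindent\emph{Proof of (b).}
Fix $k$. By (C2) and (C3), for each $c$ there is a unique $\varepsilon(c)\in\N$ such that
\[
a_{c\res m}(\varepsilon(c))=e_k^{c\res m}\quad\text{for all }m>k,
\]
and $\varepsilon(c)$ depends only on $c\res(k+1)$.

Let $c=s_n\cat0\cat z$ and $d=s_n\cat1\cat z$, where $n\in I_k$. Then $c\sim d$. By (C3), (C4) and the injectivity of the maps $u_{m,i}$, we have $e_k^{c\res m}\ne e_k^{d\res m}$ for all $m>n$. Thus $\pi_{c,d}(\varepsilon(c))\ne\varepsilon(d)$. Since $M_c$ is rigid, $\pi_{c,d}$ is the only isomorphism $M_c\to M_d$. Hence
\[
(M_c,\varepsilon(c))\not\cong(M_d,\varepsilon(d)).
\]
It follows that, for all $w\in\N^\N$ and $i\in\N$, the analytic set $\{c:(M_c,\varepsilon(c))\cong(h(w),i)\}$ is $G_k$-independent. The union of these sets over $i$ is the preimage of the $E$-class of $p(w)$.
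\end{proof}

\section{From the homomorphism to an embedding}\label{sec:emb}

Fix $\varphi$ as in Proposition~\ref{prop:hom}, and let $E'=\{(c,d):\varphi(c)\mathrel E\varphi(d)\}$. This is a Borel equivalence relation containing $\sim$. Put $I_{<k}=\bigcup_{j<k}I_j$ and $I_{\ge k}=\N\setminus I_{<k}$, and let
\[
Z_k=\{(c,d)\in2^\N\times2^\N:c\res I_{<k}=d\res I_{<k}\}.
\]

\begin{lemma}\label{lem:meager}
For each $k$, the set $E'\cap Z_k$ is meager in $Z_k$.
\end{lemma}

\begin{proof}
Let $\tau$ be a finite partial function from $I_{\ge k}$ to $2$. Consider the set of $z\in2^{I_{<k}}$ for which there is $n\in I_k$ with $\tau\subseteq s_n$ and $s_n\res I_{<k}\subseteq z$. This set is open, and it is dense by \eqref{eq:dense}. So comeagerly many $z$ lie in all these sets. Fix such a $z$.

Let $Y\subseteq2^\N$ be analytic and $G_k$-independent. We claim that $Y_z=\{y\in2^{I_{\ge k}}:z\cup y\in Y\}$ is meager. Otherwise it is comeager in some $[\tau]$. Choose $n$ for $\tau$ as above. Then $Y_z$ is comeager in $[s_n\res I_{\ge k}]$, and changing coordinate $n$ is a homeomorphism of this set. So this set contains two points $y,y'\in Y_z$ that differ exactly at $n$. But then $z\cup y$ and $z\cup y'$ are joined by an edge of $G_k$, a contradiction.

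By Proposition~\ref{prop:hom}(b), every $E'$-class therefore has a meager section at $z$. Identify $Z_k$ with $2^{I_{<k}}\times2^{I_{\ge k}}\times2^{I_{\ge k}}$ and apply the Kuratowski--Ulam theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:meager}, for each $k$ there is a decreasing sequence $(U_{k,n})_{n\in\N}$ of symmetric, dense, relatively open subsets of $Z_k$ whose intersection is disjoint from $E'$.

We recursively choose nonempty binary strings $r_{n,0},r_{n,1}$ of equal length. Writing $l_n=\sum_{m<n}|r_{m,0}|$, we require:
\begin{enumerate}
\item[(R1)] $r_{n,0}(j)=r_{n,1}(j)$ whenever $l_n+j\in I_{<k_n}$;
\item[(R2)] if $\sigma,\tau\in2^{l_n}$ agree on $I_{<k_n}$, then
\[
([\sigma\cat r_{n,0}]\times[\tau\cat r_{n,1}])\cap Z_{k_n}\subseteq U_{k_n,n}
\quad\text{and}\quad
\varphi([\sigma\cat r_{n,0}])\cap\varphi([\tau\cat r_{n,1}])=\emptyset.
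\]
\end{enumerate}
At stage $n$, start with $r_0=r_1=(0)$ and treat the finitely many pairs $(\sigma,\tau)$ in turn. As long as $r_0,r_1$ satisfy (R1), the set $([\sigma\cat r_0]\times[\tau\cat r_1])\cap Z_{k_n}$ is nonempty and open in $Z_{k_n}$. So it contains a pair $(c,d)\in U_{k_n,n}\setminus E'$, and for this pair $\varphi(c)\ne\varphi(d)$. Extend $r_0$ and $r_1$ along $c$ and $d$ to a sufficiently large common length. This preserves (R1) and, by the continuity of $\varphi$, secures (R2) for $(\sigma,\tau)$. Further extensions preserve (R2).

Define a continuous map $\psi\colon2^\N\to2^\N$ by
\[
\psi(c)=r_{0,c(0)}\cat r_{1,c(1)}\cat r_{2,c(2)}\cat\cdots.
\]
We show that $\varphi\circ\psi$ embeds $\sim$ into $E$. It is injective: if $c$ and $d$ first differ at $n$, apply (R2) with $\sigma=\tau=\psi(c)\res l_n$.

By (R1), if $\psi(c)$ and $\psi(d)$ differ at a coordinate in $I_{<k}$ belonging to the $n$th block, then $c(n)\ne d(n)$ and $n\in I_{<k}$. Consequently:
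\begin{itemize}
\item[$(*)$] if $c$ and $d$ differ at only finitely many points of $I_{<k}$, then so do $\psi(c)$ and $\psi(d)$.
\end{itemize}
In particular, $c\sim d$ implies $\psi(c)\sim\psi(d)$, and hence $\psi(c)\mathrel{E'}\psi(d)$.

Now suppose that $c\not\sim d$, and let $k$ be least such that $c$ and $d$ differ at infinitely many points of $I_k$. By $(*)$, we can change finitely many coordinates of $\psi(d)$ to obtain $y$ with $(\psi(c),y)\in Z_k$. Consider any $n\in I_k$ such that $c(n)\ne d(n)$ and all the changed coordinates are below $l_n$. The strings $\psi(c)\res l_n$ and $y\res l_n$ agree on $I_{<k}$, and they are followed in $\psi(c)$ and $y$ by $r_{n,c(n)}$ and $r_{n,d(n)}$. By (R2) and the symmetry of $U_{k,n}$, we get $(\psi(c),y)\in U_{k,n}$. There are infinitely many such $n$, so $(\psi(c),y)\notin E'$. Since $y\sim\psi(d)$, it follows that $(\psi(c),\psi(d))\notin E'$.
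\end{proof}

\section{Group actions}

The equivalence in the next proposition is known: one direction is noted in \cite{Mi}, and the other is due to Greb\'ik \cite{Gr1}. We include a short proof in the form that we need.

The proof uses the following selection theorem of Kechris; see \cite[\S5.4]{Gao}. Let $R$ be an equivalence relation on a standard Borel space that is Borel reducible to equality on a standard Borel space. Suppose that each class $C$ carries a $\sigma$-ideal $\mathcal I_C$ with $C\notin\mathcal I_C$, and that $\{x:A_x\in\mathcal I_{[x]_R}\}$ is Borel for every Borel $A\subseteq R$. Then some Borel set meets each $R$-class in exactly one point.

\begin{proposition}\label{prop:lac}
Let $\Gamma\curvearrowright X$ be a Borel action of a Polish group on a Polish space, with $E^X_\Gamma$ Borel. The action is $\sigma$-lacunary if and only if $E^X_\Gamma$ is essentially countable.
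\end{proposition}

\begin{proof}
A set that is lacunary for a neighborhood of the identity meets each orbit in a countable set. So a $\sigma$-lacunary action has a Borel set meeting each orbit in a nonempty countable set, and the Lusin--Novikov theorem \cite[18.10]{Ke} gives essential countability.

Conversely, let $r$ be a Borel reduction of $E^X_\Gamma$ to a countable Borel equivalence relation, and let $(\Delta_n)$ be a basis of open neighborhoods of the identity. Put
\[
Y_n=\{x:r(\gamma\cdot x)=r(x)\text{ for comeagerly many }\gamma\in\Delta_n\},\qquad Y=\bigcup_nY_n.
\]
These sets are Borel, because category quantifiers preserve Borel sets \cite[16.1]{Ke}. For each $x$, the Borel map $\gamma\mapsto r(\gamma\cdot x)$ has countable range, so its restriction to some comeager set is locally constant. Hence $\gamma\cdot x\in Y$ for comeagerly many $\gamma$.

Let $R$ be the relation $r(x)=r(y)$ on $Y$. Each $R$-class $C$ lies within one orbit. Choose $x\in C$, and let $\mathcal I_C$ consist of the sets $A\subseteq C$ for which $\{\gamma:\gamma\cdot x\in A\}$ is meager. This $\sigma$-ideal does not depend on $x$. It does not contain $C$, by the definition of $Y$ and the previous paragraph, and the Borelness condition follows from \cite[16.1]{Ke}. So there is a Borel set $B\subseteq Y$ meeting each $R$-class exactly once. It meets each orbit in a nonempty countable set.

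Put $B_n=B\cap Y_n$. The invariant sets $X_n=\Gamma\cdot B_n$ cover $X$, and they are Borel by the Lusin--Novikov theorem. Suppose that $x,y\in B_n$ and $y=\delta\cdot x$, where $\delta\in\Delta_n$. The open set $\Delta_n\cap\Delta_n\delta$ is nonempty, and comeagerly many of its elements $\gamma$ satisfy
\[
r(x)=r(\gamma\cdot x)=r(\gamma\delta^{-1}\cdot y)=r(y).
\]
Thus $x=y$, and $B_n$ is $\Delta_n$-lacunary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lac}]
The orbit equivalence relation of any Borel action of a non-archimedean Polish group is classifiable by countable structures \cite[\S\S1.5, 2.3, 2.7]{BK}. Apply Theorem~\ref{thm:main} and Proposition~\ref{prop:lac}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Hjorth \cite{Hj} proved that, under these hypotheses, exactly one of the following holds: $E^X_\Gamma$ is classifiable by countable structures, or some turbulent Polish $\Gamma$-space admits a continuous equivariant injection into $X$. In the first case, apply Corollary~\ref{cor:lac}. In the second case, $E^X_\Gamma$ is not essentially countable, because countable Borel equivalence relations are classifiable by countable structures. So the action is not $\sigma$-lacunary, by Proposition~\ref{prop:lac}.
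\end{proof}

\end{document}
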